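\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Om}{\mathcal O}
\newcommand{\U}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\Gamma}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

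\begin{document}
\title[Lifting torsion Galois representations]{The exact obstruction to lifting two-dimensional torsion Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime, $\Om$ the ring of integers of a finite extension of $\Q_p$, and $F$ a totally real field. We prove that a continuous representation $\rho_n:G_F\to\GL_2(\Om/\pi^n)$ has an odd geometric lift to $\Om$ with distinct Hodge--Tate weights if and only if it has local lifts of this kind which satisfy a reciprocity law. Nothing is assumed about the image of $\rho_n$. If $p$ is odd and the residue field is not $\F_3$, it is equivalent to ask for a lift modulo $\pi^{2n}$ which lifts locally. For every $p$ we show that local lifts alone do not suffice. Over $\Q$ the criterion decides which $\rho_n$ come from newforms.
\end{abstract}
\maketitle

\section{Introduction}

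This article takes up the problem studied by Camporino in \cite{Cam}, which continues \cite{CP}. He shows that an odd representation $\rho_n:G_\Q\to\GL_2(\Om/\pi^n)$, with $\Om$ ramified over $\Z_p$, has a modular lift with prescribed restrictions to inertia. He assumes that $p>5$, that the image of $\rho_n$ is large, that $\rho_n$ is ordinary at $p$, and that the prescribed local lifts avoid a certain bad shape. Here we drop these hypotheses, work over any totally real field $F$, and find the exact condition for a geometric lift to exist.

One would like to prove that $\rho_n$ lifts as soon as it lifts locally. This turns out to be false, because the local lifts must also satisfy a reciprocity law of Brauer--Manin type.

\begin{defi}
Let $\rho_n:G_F\to\GL_2(\Om/\pi^n)$ be continuous. Fix a lift $\delta:G_F\to\Om^\times$ of $\det\rho_n$ which is an integral power of the cyclotomic character times a character of finite order. A \emph{local family} is a collection of lifts $\rho_v:G_v\to\GL_2(\Om)$ of $\rho_n|_{G_v}$ with determinant $\delta$, one for each place $v$, such that $\rho_v$ is unramified for almost all $v$, odd for $v\mid\infty$, and de Rham with distinct labelled Hodge--Tate weights for $v\mid p$. A lift of $\rho_n$ is \emph{geometric} if its restrictions form a local family.

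Each $\rho_v$ is a section over $G_v$ of the group
\[
\mathcal G=\{(g,\gamma)\in\GL_2(\Om)\times G_F:\ g\equiv\rho_n(\gamma)\bmod\pi^n,\ \det g=\delta(\gamma)\}.
\]
The family is \emph{reciprocal} if $\sum_v\inv_v(\rho_v^*\beta)=0$ for all $\beta\in H^2(\mathcal G,\mu_{p^\infty})$.
\end{defi}

The sum is finite, and only a finite quotient of $H^2(\mathcal G,\mu_{p^\infty})$ is needed in the proof. Our main result is the following.

\begin{thmA}
Let $p$, $\Om$, $n\ge1$, $\rho_n$ and $\delta$ be arbitrary. There is an integer $m\ge n$ such that the following are equivalent.
\begin{enumerate}
\item $\rho_n$ has a geometric lift $\rho:G_F\to\GL_2(\Om)$.
\item $\rho_n$ has a reciprocal local family.
\item $\rho_n$ has a lift modulo $\pi^m$ which has a local family.
\end{enumerate}
If $p$ is odd and $\Om/\pi\ne\F_3$, one can take $m=2n$.

Let $(\rho_v)$ be a family as in (2) or (3), let $t\geq n$, and let $S$ be a finite set containing the places above $p\infty$ and those where $\rho_v$ is ramified. Then $\rho$ can be chosen so that:
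\begin{itemize}
\item For $v\in S$, $\rho|_{G_v}$ is congruent modulo $\pi^t$ to a $\GL_2(\Om)$-conjugate of $\rho_v$.
\item For $v\in S$ prime to $p$, $\rho|_{I_v}\simeq\rho_v|_{I_v}$ over $\GL_2(\Om)$.
\item For $v\mid p$, $\rho|_{G_v}$ has the Hodge--Tate weights and inertial type of $\rho_v$.
\item For $v\notin S$, $\rho|_{I_v}$ is unipotent.
\item The image of $\rho$ contains $\ker(\SL_2(\Om)\to\SL_2(\Om/\pi^n))$.
\end{itemize}
\end{thmA}

Over $\Q$ the lifts are modular (see Theorem \ref{modular}). Our second result locates the failure of the local--global principle. Let $\omega$ be the cyclotomic character modulo $p$.

\begin{thmB}
Let $F=\Q$.
\begin{enumerate}
\item[(a)] Let $p\ge5$ and let $\rho_n$ be odd, with $\bar\rho^{ss}$ not a twist of $1\oplus\omega$. If $\rho_n$ lifts to $\Om$ locally at every prime, and the lift at $p$ is de Rham with distinct weights, then $\rho_n$ has a geometric lift to $\Om$ for a suitable $\delta$.
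\item[(b)] For every prime $p$ there is a $\rho_n$ with $\Om=\Z_p[\zeta_p]$ and $\bar\rho=\omega\oplus1$ which has a local family, but has no lift modulo $\pi^{2n-1}$, even after extending $\Om$.
\end{enumerate}
\end{thmB}

As in \cite{Cam}, the proof of Theorem A has two stages. First we reach a large exponent $M$. This is an embedding problem with nilpotent kernel, and the solution must have unipotent inertia at the new primes if it is to lift further. We show that reciprocity is the only obstruction to such problems (Theorem \ref{embed}). Then we bound the exponent of a dual Selmer group independently of $M$, and pass to characteristic zero by successive approximation.

Khare and Ramakrishna \cite{KR} obtained results close to those of \cite{Cam}. Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2} lift mod $\pi$ representations valued in reductive groups, under hypotheses on $p$ and on the residual image, and in general after extending $\Om$. They remark that their method applies modulo $\pi^n$, and Nikoloski and Patrikis \cite{NP} have recently generalized both papers to that setting. These works give sufficient conditions for lifting, and Theorem B(a) largely overlaps with them. What is new here is the necessary and sufficient condition, valid for all $p$ and all images, together with the level $2n$ and the counterexamples. For non-liftable mod $p$ representations of larger dimension see \cite{Sca}.

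Several ideas are borrowed. The second stage is a version of the relative deformation theory of \cite{FKP1}, with the trivial primes of \cite{HR}. The Brauer--Manin obstruction for embedding problems is studied in \cite{PS}. Demeio \cite{Dem}, building on the descent of Harpaz and Wittenberg \cite{HW}, proved that it is the only obstruction for solvable kernels. We need in addition to control inertia at the new primes, so we give a complete proof in the nilpotent case. Our covers imitate the quasi-trivial tori of \cite{HW}, and Proposition \ref{exact} is modelled on Demeio's triple variation, whose combinatorics goes back to A.~Smith. Lemma \ref{weak} adapts a pigeonhole argument from the proof of Shafarevich's theorem \cite[Ch.~IX]{NSW}, which is related to the doubling method of \cite{KLR}.

We do not make $m$ explicit when $p=2$ or $\Om/\pi=\F_3$. Also, unlike those of \cite{Cam}, our auxiliary primes have norm congruent to $1$ modulo $p$.

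Sections 2 and 3 contain the local theory, away from $p$ and at $p$. Section 4 treats embedding problems. Section 5 constructs the lift. Section 6 computes the obstruction and finishes the proofs of Theorems A and B. Section 7 concerns modularity.

\subsection{Notation and conventions}
The fraction field of $\Om$ is $K$, its residue field is $\F$, and $\val(\pi)=1$, $\val(p)=e$. We put $\mu=\mu_{p^\infty}$, write $\chi$ for the cyclotomic character, and put $V^*=\Hom(V,\mu)$. For a prime $w\nmid p$ of norm $q_w$, $\sigma_w$ is a Frobenius lift and $\tau_w$ generates the $p$-part of tame inertia. When we apply Chebotarev's theorem we choose the decomposition group at $w$ freely. We let $\g=\mathfrak{sl}_2(\Om)$, with basis $e_1=\mat100{-1}$, $e_2=\mat0100$, $e_3=\mat0010$, and we put
\[
N_j=\ker(\SL_2(\Om)\to\SL_2(\Om/\pi^j)).
\]
For local and global duality we refer to \cite[Ch.~VII, VIII]{NSW}.

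\section{Local deformation theory at $v\nmid p$}

Put $d_v=3$ for finite $v\nmid p$, $d_v=3+[F_v:\Q_p]$ for $v\mid p$, and $d_v=2$ for $v\mid\infty$. As $F$ is totally real, $\sum_v(d_v-3)=0$.

\begin{defi}
A \emph{chart of depth $c$} at $\rho_v$ is a family of representations $\rho_{v,t}=(1+\pi^c\Phi_t)\rho_v$, for $t\in(\pi\Om)^{d_v}$, with constant determinant and the following properties. The entries of each $\Phi_t(g)$ are power series in $\Om[[t]]$ without constant term. The linear terms $z_1,\dots,z_{d_v}\in Z^1(G_v,\g)$ are independent modulo $\pi$, and their span $T_v$ contains all coboundaries.
\end{defi}

For $j\ge r\ge1$, $t\in\pi^r\Om^{d_v}$ and $x\in\Om^{d_v}$, Taylor expansion gives
\begin{equation}\label{taylor}
\rho_{v,t+\pi^jx}\equiv\Bigl(1+\pi^{c+j}\sum x_iz_i\Bigr)\rho_{v,t}\pmod{\pi^{c+j+r}}.
\end{equation}

\begin{lemma}\label{manifold}
Suppose that $\rho_v$ lies on a $K$-analytic manifold of representations with constant determinant, of dimension $d_v$ and locally stable under conjugation. Then every neighbourhood of $\rho_v$ in it contains a chart.
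\end{lemma}
\begin{proof}
We identify a representation with its values on finitely many topological generators of $G_v$. Choose a parametrization whose differential is a basis of the integral cocycles in the tangent space, and replace $t$ by $\pi^ct$ with $c$ large. The required integrality then holds on the generators, hence on $G_v$.
\end{proof}

\begin{prop}\label{away}
Let $v\nmid p$, with $\rho_v$ odd if $v\mid\infty$. There is a chart at $\rho_v$ whose members are $\GL_2(\Om)$-conjugate to $\rho_v$ on inertia.
\end{prop}
\begin{proof}
If $v\mid\infty$, use the conjugacy class of $\rho_v$. Otherwise let $C$ be the centralizer of $\rho_v(I_v)$ in $\GL_{2,K}$. Consider the representations with determinant $\det\rho_v$ which are conjugate to $\rho_v$ on $I_v$. Such a representation is given by a point of $\GL_2/C$ and the image of Frobenius, which varies in a torsor under a conjugate of $C\cap\SL_2$. This is a manifold of dimension $(4-\dim C)+(\dim C-1)=3$. Near $\rho_v$ the conjugating matrix can be taken near $1$, so Lemma \ref{manifold} applies.
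\end{proof}

At the auxiliary primes we need to know the depth. Define a tame representation $\St(a,x,y)$ of $G_w$ by $\sigma_w\mapsto a\mat{q_w}y01$ and $\tau_w\mapsto\mat1x01$.

\begin{lemma}\label{steinberg}
Suppose $c=\min(\val x,\val(q_w-1))\ge1$. There is a chart of depth $c$ at $\St(a,x,0)$ whose members are unipotent on inertia. If $x=0$ and $r\le c$, then $T_w/\pi^r$ consists of the homomorphisms $z:G_w\to\g/\pi^r$ with $z(\sigma_w)_{11}=0$ and $z(\tau_w)\in\Om e_2$.
\end{lemma}
\begin{proof}
Conjugate $\St(a,x+\pi^ct_1,\pi^ct_2)$ by $\mat10{t_3}1$. The values of $z_1,z_2,z_3$ on $(\sigma_w,\tau_w)$ are
\[
(0,e_2),\qquad(e_2,0),\qquad\pi^{-c}\bigl((1-q_w^{-1})e_3,\ -xe_1+x^2e_2\bigr).
\]
These are independent modulo $\pi$. The coboundary of $e_i$ is a multiple of $z_i$.
\end{proof}

\section{Local deformation theory at $p$}

\begin{prop}\label{atp}
Let $v\mid p$ and let $\rho_v$ be de Rham with distinct labelled weights. There is a chart at $\rho_v$ whose members are de Rham with the same weights and inertial type.
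\end{prop}
\begin{proof}
We use the following results of \cite[\S3.3]{Kis} and \cite[\S3.3]{BG}. The potentially semistable lifts with given determinant, inertial type and regular Hodge type are the points of a quotient of the framed lifting ring. Its generic fibre has pure dimension $3+[F_v:\Q_p]$, and is regular at every point whose Weil--Deligne representation $D$ has $\Hom(D,D(1))=0$. The potentially crystalline quotient has a regular generic fibre of the same dimension. If the type is only defined over an extension of $K$, these loci descend to $K$, since they are Galois stable.

If $\rho_v$ is potentially crystalline we use the second ring. Otherwise $D$ is a twist of the Steinberg parameter, so $\Hom(D,D(1))=0$ and we use the first. In both cases $\rho_v$ is a smooth $K$-point, and Lemma \ref{manifold} applies.
\end{proof}

\section{Embedding problems with prescribed inertia}

In this section $F$ may be any number field. All groups are profinite and act on $\mu$ through a character $\chi$. We write $H^i(G)=H^i(G,\mu)$, and $H_i(G)$ for the Pontryagin dual, which is homology with coefficients in $\Z_p(-1)$. We fix a generator of $\Z_p(1)$, so that twisting does not change underlying groups.

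For a surjection $E\to\G$ with kernel $N$, let $H^i(E/\G)$ be the cohomology of the quotient $C^\bullet(E,\mu)/C^\bullet(\G,\mu)$ of normalized cochains, and let $H_i(E/\G)$ be its dual. The rows $b\ge1$ of the Hochschild--Serre spectral sequence $H_a(\G,H_b(N))$ converge to $H_{a+b}(E/\G)$. In particular we have an exact sequence
\begin{equation}\label{HS}
H_2(\G,H_1(N))\to H_2(N)_\G\to H_2(E/\G)\to H_1(\G,H_1(N))\to0 .
\end{equation}
For surjections $E\to\G'\to\G$ there is an exact sequence
\begin{equation}\label{triple}
H_3(\G'/\G)\xrightarrow{\partial}H_2(E/\G')\to H_2(E/\G)\to H_2(\G'/\G),
\end{equation}
and $\partial$ factors through $H_3(\G')$. If $x\in N$ and $y\in E$ commute and $\chi(y)=1$, the \emph{symbol} $\{x,y\}\in H_2(E/\G)$ is the functional $\beta\mapsto\beta(x,y)-\beta(y,x)$. It is bimultiplicative on commuting subgroups.

\subsection{The obstruction class}
A \emph{problem} consists of the following data:
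\begin{itemize}
\item a group $\G=\Gal(L/F)$, with $L$ finite over $F(\mu)$;
\item an extension $E$ of $\G$ by a finite $p$-group $N$;
\item lifts $r_v:G_v\to E$ of the maps $G_v\to\G$ at all places, almost all unramified.
\end{itemize}
The group $H_2(E/\G)$ is finite. Since $\chi$ has finite kernel, every small open subgroup of $E$ is central, isomorphic to $\Z_p$, and injects into $\G$. So an element of $\G$ near $1$ has a canonical lift near $1$. Throughout, $S$ is a finite set containing the places above $p\infty$ and those where $r_v$ is ramified, and $G_S$ is the Galois group with ramification restricted to $S$.

Let $\beta$ be a $2$-cochain on $E$ such that $d\beta$ is inflated from $\G$. As $H^3(G_F,\mu)=0$, we have $d\beta=d\gamma$ for a cochain $\gamma$ on $G_F$. Then $\beta-\gamma$ is a cocycle on $E\times_\G G_F$, and
\[
o(\beta)=\sum_v\inv_v(r_v^*\beta-\gamma)
\]
defines a class $o(E/\G)\in H_2(E/\G)$. By reciprocity it does not depend on $\gamma$, and it vanishes if the $r_v$ come from a global lift. It is functorial. Its definition does not use the surjectivity of $G_F\to\G$.

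\begin{lemma}\label{change}
(a) The class $o(E/\G)$ does not change if we conjugate $r_v$ by an element of $N$, or replace an unramified $r_v$, with $v\nmid p\infty$, by another unramified lift.

(b) Let $\{x,y\}$ be a symbol, and let $r_w$ be unramified with $r_w(\sigma_w)$ sufficiently near $y$. Keeping $r_w(\sigma_w)$ and sending $\tau_w$ to $x$ changes $o(E/\G)$ by $\pm\{x,y\}$, with a universal sign. By Chebotarev's theorem and (a), this can be done at infinitely many $w$.
\end{lemma}
\begin{proof}
Part (a) holds because inner automorphisms act trivially on cohomology and $H^2(\hat\Z,\mu)=0$. In (b), the change in $o(\beta)$ is the invariant of a cocycle on a fixed finite abelian group generated by $\sigma_w$ and $\tau_w$, with values in a fixed $\mu_{p^k}$. Since $q_w$ is near $\chi(y)=1$, symmetric cocycles have invariant zero, and the tame symbol computes the commutator.
\end{proof}

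Suppose that $N=V$ is abelian. The group $H^2_c(G_S,V)$ classifies extensions of $G_S$ by $V$ together with conjugacy classes of splittings over the $G_v$, $v\in S$. So the problem has a class $\epsilon$ in it, which vanishes exactly when there is a lift $G_S\to E$ conjugate to $r_v$ at each $v\in S$. Poitou--Tate duality gives
\[
H^2_c(G_S,V)=H^1(G_S,V^*)^\vee=H_1(G_S,V(-1)).
\]
The images of $\epsilon$ and of $o(E/\G)$ in $H_1(\G,V(-1))$ are given by the same cochain formula. We call this element $o^{\rm lin}$.

Multiplying $r_w$ by a cocycle $z$ adds to $\epsilon$ the local duality functional of $z$. If $G_w$ acts trivially on $V$ and on $\mu_{2|V|}$, then with $\tau_w$ suitably normalized this functional is
\begin{equation}\label{tame}
\sigma_w\otimes z(\tau_w)-\tau_w\otimes z(\sigma_w).
\end{equation}

\begin{lemma}\label{linear}
Let $X_1,\dots,X_d$ generate $V$. Let $g_1,\dots,g_d\in\G$ act trivially on $V$ and $\mu$, and suppose that $o^{\rm lin}+\sum g_j\otimes X_j=0$. Then there are primes $w_j\notin S$, with Frobenius in $\G$ arbitrarily near $g_j$, and a lift $G_F\to E$ which is unramified outside $S\cup\{w_j\}$, is conjugate to $r_v$ for $v\in S$, and sends $\tau_{w_j}$ to $X_j$.
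\end{lemma}
\begin{proof}
Every element of the kernel of $H_1(G_S,V(-1))\to H_1(\G,V(-1))$ has the form $\sum h_j\otimes X_j$ with $h_j\in\ker(G_S\to\G)$. So there are lifts $\tilde g_j\in G_S$ of the $g_j$ with $\epsilon+\sum\tilde g_j\otimes X_j=0$. Take distinct $w_j$ with Frobenius near $\tilde g_j$, and local lifts sending $\tau_{w_j}$ to $X_j$. By \eqref{tame}, the new class vanishes on those elements of $H^1(G_{S\cup\{w_j\}},V^*)$ which are unramified at the $w_j$. By local duality, we can make it zero by multiplying the $r_{w_j}$ by unramified cocycles.
\end{proof}

\begin{lemma}\label{base}
Let $\tilde\G\to\G$ be a surjection with kernel $\Delta$, and let $E_1=E\times_\G\tilde\G$. Then $H_2(E_1/\tilde\G)\to H_2(E/\G)$ is onto, and its kernel is generated by the symbols $\{x,y\}$ with $x\in N$, $y\in\Delta$.
\end{lemma}
\begin{proof}
Compare \eqref{HS} with the corresponding sequence for the spectral sequence
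\[
H_a(\G,H_b((N\times\Delta)/\Delta))\Rightarrow H_{a+b}(E_1/\tilde\G).
\]
By the K\"unneth formula, the coefficients are $H_1(N)$ for $b=1$ and $H_2(N)\oplus(H_1(N)\otimes\Delta^{\rm ab})$ for $b=2$. The last summand is generated by the symbols. A diagram chase gives the result.
\end{proof}

Now fix a subset $\U\subset N$ which contains $1$ and is stable under inversion and $E$-conjugation. Fix also a small open subgroup $Z\subset E$.

\begin{defi}
A local lift $r_w$, with $w\nmid p\infty$, is \emph{good} if it is unramified, or if $r_w(I_w)$ is generated by an element of $\U$ and some Frobenius lift maps into $Z$. A \emph{modification} of $(r_v)$ is a family which is $N$-conjugate to $r_v$ at each $v\in S$, good outside $S$, and almost everywhere unramified.
\end{defi}

After a modification we always add the newly ramified primes to $S$. A modification of a modification is again a modification.

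\begin{thm}\label{embed}
Suppose that $N$ has a series of subgroups, normal in $E$ and with abelian quotients, each of which is generated by its elements in $\U$. If $o(E/\G)=0$, there is a surjection $G_F\to E$ over $\G$ whose local restrictions are a modification of $(r_v)$.
\end{thm}

We will descend the series one term at a time. A \emph{step} consists of a problem with $N$ generated by $\U$, a quotient $\G'=E/N'$ with $N'\subset N$ and $V=N/N'$ abelian, and a class $\xi\in H_2(E/\G')$ which maps to $o(E/\G)$. By \eqref{triple} we then have $o(\G'/\G)=0$.

A \emph{solution} of the step is a surjection $s:G_F\to\G'$ over $\G$, together with a modification of $(r_v)$ which lifts the restrictions of $s$ and has the same class $o(E/\G)$. A solution makes $E\to\G'$ into a problem. Its \emph{error} is
\[
o(E/\G')-\xi\in\partial H_3(\G'/\G).
\]
To prove Theorem \ref{embed} it suffices, taking $\xi=0$ repeatedly, to find solutions with error zero.

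\subsection{Covers}
A \emph{cover} of a step is a step $(\tilde E,\tilde\G',\tilde\G,\tilde\xi)$ of the following form. The group $\tilde\G$ is a quotient of $G_F$ above $\G$. There is a map $\tilde\G'\to\G'$ over $\tilde\G\to\G$ which induces a surjection $P\to V$ of the abelian kernels, and $\tilde E=E\times_{\G'}\tilde\G'$. The class $\tilde\xi$ maps to $\xi$, and the local lifts project to a modification of $(r_v)$. We take for $\tilde\U$ the preimage of $\U$ in $\tilde N=\ker(\tilde E\to\tilde\G)$, and for $\tilde Z$ a small subgroup mapping into $Z$. A solution of a cover projects to a solution, and its error projects to the error.

\begin{lemma}\label{cover}
Every surjection $P\to V$ of finite $G_F$-modules of $p$-power order comes from a cover.
\end{lemma}
\begin{proof}
First let $P=V$, let $\tilde\G$ be given, and put $\tilde\G'=\G'\times_\G\tilde\G$. By Lemma \ref{base}, $\xi$ lifts to some $\tilde\xi$, and the difference between $o(\tilde E/\tilde\G)$ and the image of $\tilde\xi$ is a sum of symbols $\{u,y\}$ with $u\in\tilde\U$ and $y\in\ker(\tilde E\to E)$. We remove these by Lemma \ref{change}(b). The new local lifts project to good ones, so we obtain a cover.

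In general we may therefore assume that $P$ is a $\G$-module. Let $W=\ker(P\to V)$. The class $\epsilon$ of $\G'\to\G$ maps to zero in $H_1(\G,V(-1))$. Hence its boundary in $H_0(G_S,W(-1))=H_0(\G,W(-1))$ vanishes, and $\epsilon$ lifts to $H^2_c(G_S,P)$. Choose a quotient $\tilde\G$ of $G_S$ over which this lift and the finitely many classes of $H^2_c(G_S,W)$ are defined. This gives $\tilde\G'$, $\tilde E$ and local lifts above the $r_v$.

Lift $\xi$ to $\tilde\xi$, and let $\eta$ be $o(\tilde E/\tilde\G)$ minus the image of $\tilde\xi$. Let $B(\tilde E)\subset H^2(\tilde E/\tilde\G)$ be the annihilator of the symbols $\{x,y\}$ with $x\in\tilde N$ and $y\in\ker(\tilde E\to E)$; these two groups commute. As in the first paragraph, it suffices to arrange that $\eta$ vanishes on $B(\tilde E)$.

Put $E_1=\tilde E/W=E\times_\G\tilde\G$, and let $\beta\in B(\tilde E)$. It kills the symbols of pairs in $W$, so by \eqref{HS} its image in $H^2(\tilde E/E_1)$ lies in $H^1(E_1,W^*)$. It kills the symbols pairing $W$ with $\tilde N$ and with $\ker(\tilde E\to E)$, so this image is inflated from a class $\phi(\beta)\in H^1(\G,W^*)$. If $\phi(\beta)=0$, then $\beta$ comes from $H^2(E_1/\tilde\G)$, hence from $H^2(E/\G)$ by Lemma \ref{base}, and so $\eta(\beta)=0$. Therefore there is $\epsilon_W\in H^1(G_S,W^*)^\vee=H^2_c(G_S,W)$ with
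\[
\eta(\beta)=-\langle\epsilon_W,\phi(\beta)\rangle\qquad(\beta\in B(\tilde E)).
\]

Let $\mathcal W\to\tilde\G$ be the problem with class $\epsilon_W$. Put $\hat E=\tilde E\times_{\tilde\G}\mathcal W$, and let $E^+$ be its quotient by the antidiagonal copy of $W$. Make the same constructions on $\tilde\G'$. Lift $\tilde\xi$ to $\hat\xi\in H_2(\hat E/\hat\G')$ by Lemma \ref{base}, and let $\xi^+$ be its image for $E^+$. The data $E^+,\xi^+$ are of the same form as $\tilde E,\tilde\xi$, and we claim that the corresponding $\eta^+$ vanishes on $B(E^+)$.

Let $\beta^+\in B(E^+)$ and $\phi=\phi(\beta^+)$, and let $\beta_\phi\in H^2(\mathcal W/\tilde\G)$ be the image of $\phi$. The kernel of $\hat E\to E_1$ is $W\oplus W$, and the class $\beta^+-\beta_\phi$ on $\hat E$ has invariant $(\phi,0)$. So it is inflated from some $\beta\in B(\tilde E)$ with $\phi(\beta)=\phi$. Since $\hat\xi$ kills $\beta_\phi$, we get $\eta^+(\beta^+)=\eta(\beta)+\langle\epsilon_W,\phi\rangle=0$.
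\end{proof}

Recall that $H_2(V)=(\Lambda^2V)(-1)$, and that the Pontryagin product maps $\Lambda^3V$ to $H_3(V)$.

\begin{lemma}\label{free}
Every step has a cover such that:
\begin{enumerate}
\item[(a)] The map $H_2(\tilde\G,P(-1))\to H_2(\G,V(-1))$ is zero.
\item[(b)] The image of $H_1(\tilde\G,H_2(P))$ in $H_1(\G,H_2(V))$ lies in the span of the classes $\iota\otimes(X\wedge\iota X)$, where $\iota$ is a complex conjugation and $X\in V$.
\item[(c)] The image of $H_3(P)$ in $H_3(V)$ comes from $\Lambda^3V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U\subset G_F$ be a small open normal subgroup, and choose a surjection $P_U=\Z_p[G_F/U]^d\to V$. We take $P=P_U/p^k$ with $k$ large. The maps in (a) and (b) factor through the homology of the image $\G_U$ of $G_F$ in $\G\times G_F/U$. The kernel of $\G_U\to G_F/U$ is $\Z_p$, so (a) follows from Shapiro's lemma. Part (c) holds for large $k$ because $H_3(P_U)=\Lambda^3P_U$ and $H_3(V)$ is finite.

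For (b), represent by cocycles $\phi$ the finitely many classes in $H^1(\G,\Alt(V,\mu))$ which satisfy $\phi(\iota)(X,\iota X)=0$ for all $\iota$ and $X$. Let $U_0$ be an open normal subgroup of $G_F$ which acts trivially on $V$ and on which they all vanish. Every involution in $G_F$ is a complex conjugation. By compactness, if $U\subset U_0$ is small, every $g$ with $g^2\in U$ lies in $U_0$ or in some $\iota U_0$.

The module $\Lambda^2P_U$ is a sum of modules induced from the stabilizers of unordered pairs $x,y$ of basis elements. An element $g$ of such a stabilizer either lies in $U_0$, or lies in some $\iota U_0$ and satisfies $gx=y$. In both cases $\phi(g)(x,y)=0$. By Shapiro's lemma $\phi$ dies in $H^1(\G_U,\Alt(P_U,\mu))$, hence already for $P$ if $k$ is large. This is dual to (b).
\end{proof}

\subsection{Solving a step}

\begin{lemma}\label{weak}
Every step has a solution.
\end{lemma}
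\begin{proof}
Take a cover as in Lemma \ref{free}. We work with the abelian problem $\tilde\G'\to\tilde\G$, whose obstruction is zero. Let $X_1,\dots,X_d$ be generators of $P$ which come from $\tilde\U$. Put $\mathcal T=(P\otimes P)(-1)_{\tilde\G}$, and let $t\mapsto t'$ exchange the two factors. For $Y\in P^d$ put $[Y]=\sum X_j\otimes Y_j\in\mathcal T$. Every element of $\mathcal T$ has this form. A bar will denote images under $P\to V$.

We construct lifts $s_1,s_2,\dots:G_F\to\tilde\G'$, all conjugate to the given local lifts on $S$. Outside $S$, the lift $s_a$ is ramified only at its own new primes $w_{a,1},\dots,w_{a,d}$, and $s_a(\tau_{a,j})=X_j$. The elements $\sigma_{a,j}$ lie in a fixed small neighbourhood of $1$ in $\tilde\G$. So $s_b(\sigma_{a,j})$ is an element $Y_{ab,j}\in P$ times a central element near $1$. Lemma \ref{linear} with $g_j=1$ gives $s_1$. Put $\kappa=[Y_{11}]-[Y_{11}]'$.

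\emph{Claim.} Given $s_1,\dots,s_{b-1}$, we can choose $s_b$ with any prescribed values $Y_{ab},Y_{ba}\in P^d$, for $a<b$, such that
\begin{equation}\label{link}
[Y_{ab}]-[Y_{ba}]'=\kappa .
\end{equation}

Let $\G_b$ be the fibre product of $b-1$ copies of $\tilde\G'$ over $\tilde\G$. The inertia groups show that $(s_1,\dots,s_{b-1})$ maps onto $\G_b$. Pull the problem back to $\G_b$, and give it the unramified lift with value $Y_{ab,j}$ at $w_{a,j}$. We apply Lemma \ref{linear} with $g_j=(Y_{ba,j})_a\in P^{b-1}\subset\G_b$.

To check its hypothesis, compare the local lifts with those of the global lift $s_1$, using \eqref{tame}. Central elements near $1$ contribute nothing, being $|P|$-th powers of central elements which act trivially on $P(-1)$. We find that $o^{\rm lin}+\sum g_j\otimes X_j$ is the image of the element of $\mathcal T^{b-1}$ whose $a$-th coordinate is
\[
([Y_{a1}]-[Y_{1a}]')-([Y_{ab}]-[Y_{ba}]').
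\]
The first bracket is $\kappa$ for $a=1$, and it is $-\kappa'=\kappa$ for $a>1$, by induction. This proves the claim.

Next compare the given local lifts with those of $s_a$. Both families have obstruction zero, so Lemma \ref{change} gives $\sum_j\{X_j,Y_{aa,j}\}=0$. By \eqref{HS} and Lemma \ref{free}(a), $\sum\bar X_j\wedge\bar Y_{aa,j}=0$ in $H_2(V)_\G$. Thus $[\bar Y_{aa}]$ is of the form $t+t'$ plus an integral combination of the $\bar X_j\otimes\bar X_j$. We remove the latter by multiplying the $\sigma_{a,j}$ by powers of the $\tau_{a,j}$, which changes no other $Y_{ab}$ or $Y_{ba}$.

In particular $\bar\kappa=0$. The kernel of $P\otimes P\to V\otimes V$ is generated by $P\otimes W$ and $W\otimes P$, where $W=\ker(P\to V)$. So any $\bar Y_{ab},\bar Y_{ba}\in V^d$ with $[\bar Y_{ab}]=[\bar Y_{ba}]'$ lift to a solution of \eqref{link}, and may be prescribed.

For each value $Y\in V^d$ which occurs as some $\bar Y_{aa}$, fix $t$ with $[Y]=t+t'$. Fix $A\in V^d$ with $[A]=t$ and put $B=Y-A$, so that $[B]=t'$. Each time we construct a new lift, we follow these rules for all values $Y$ at once.
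\begin{itemize}
\item If $Y$ has occurred exactly once, at $a$, and the new index is $b$, we prescribe $(\bar Y_{ab},\bar Y_{ba})=(-A,-B)$.
\item If $Y$ has occurred exactly twice, at $a<b$, and the new index is $c$, we prescribe $(\bar Y_{ac},\bar Y_{ca})=(B,A)$ and $(\bar Y_{bc},\bar Y_{cb})=(A,B)$.
\end{itemize}
Eventually some $Y$ occurs three times, at $a<b<c$. Let $s:G_F\to\G'$ be the projection of $s_as_c^{-1}s_b$. It is a homomorphism because $s_as_c^{-1}$ is a cocycle. At the three sets of new primes it sends $\tau$ to $\pm\bar X_j$, and the $V$-components of its values on Frobenius are
\[
Y-A-B,\qquad -B+Y-A,\qquad A+B-Y,
\]
which all vanish. So $s$ is surjective and has good lifts to $E$ at these primes. It is unramified at the other primes outside $S$, and it lifts to a conjugate of $r_v$ for $v\in S$. By Lemma \ref{change}, with $y=1$, the class $o(E/\G)$ is unchanged.
\end{proof}

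\begin{lemma}\label{cubic}
Every step has a solution whose error lies in $\partial(\Lambda^3V)$.
\end{lemma}
\begin{proof}
The spectral sequence gives a filtration $\mathcal F_0\subset\mathcal F_1\subset H_3(\G'/\G)$. Here $\mathcal F_0$ is the image of $H_3(V)$, the group $\mathcal F_1/\mathcal F_0$ is a quotient of $H_1(\G,H_2(V))$, and $H_3(\G'/\G)/\mathcal F_1$ embeds in $H_2(\G,V(-1))$.

Suppose $p=2$. For a real place $v$ and $x\in V^{G_v}$, let $x\times[v]\in H_3(\G'/\G)$ be the product of $x$ with the generator $[v]$ of $H_2(G_v)=\Z/2$. Let $\mathcal R$ be the span of these classes, and put $\mathcal R=0$ if $p$ is odd. Conjugating $r_v$ by a lift of $x$ to $N$ preserves a solution. By the standard homotopy formula for an inner automorphism, it adds $\partial(x\times[v])$ to the error. So it suffices to get the error into $\partial(\Lambda^3V+\mathcal R)$.

We check that $(X+\iota X)\times[v]$, where $G_v=\langle\iota\rangle$, lies in $\mathcal F_1$ and represents $\iota\otimes(X\wedge\iota X)$. By functoriality we may take the split extension of $G_v$ by $V=\Z_2[G_v]$, with $X=1$. Then the spectral sequence gives $H_3(\G'/\G)=H_1(G_v,H_2(V))=\Z/2$, generated by $\iota\otimes(X\wedge\iota X)$. This group is also the equivariant homology of the pointed torus $S^1\times S^1$, with the factors exchanged. The action is free outside the diagonal and the quotient has dimension $2$. So the degree $3$ homology comes from the diagonal circle, where it is generated by $(X+\iota X)\times[v]$. For odd $p$ the classes $\iota\otimes(X\wedge\iota X)$ are zero.

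Now take three successive covers as in Lemma \ref{free}, and solve the third by Lemma \ref{weak}. By (a), the group $H_3$ of the third cover maps into the group $\mathcal F_1$ of the second. By (b), this maps into the group $\mathcal F_0+\mathcal R$ of the first. By (c), this maps into $\Lambda^3V+\mathcal R$.
\end{proof}

\begin{prop}\label{exact}
If $N'$ is generated by its elements in $\U$, the step has a solution with error zero.
\end{prop}
\begin{proof}
List the elements of $\Lambda^3V$ as $\lambda_1,\dots,\lambda_R$. Apply Lemma \ref{cubic} to the $R$-fold fibre power of the step over $\G$, with the diagonal local lifts, the diagonal class, and the set $\U^R$. We get solutions $s_1,\dots,s_R$, with errors $\partial\nu_i$ for some $\nu_i\in\Lambda^3V$. Together they map onto the fibre power $\G_1$ of $\G'$.

Put $\G_1'=V\rtimes\G_1$, and define $f_i:\G_1'\to\G'$ by $f_i(x,\gamma)=x\gamma_i$. Let $E_1\to\G_1'$ be the fibre product of the $R$ pullbacks of $E\to\G'$ along the $f_i$. The kernel of $E_1\to\G_1$ consists of the tuples in $N^R$ which are constant modulo $N'$, so it is generated by its elements in $\U^R$. The local lifts belonging to the $s_i$ give local lifts to $E_1$ above the zero section $G_F\to\G_1'$. Their obstruction class $\xi_0\in H_2(E_1/\G_1')$ maps to $o(E_1/\G_1)$, and $f_{i*}\xi_0=\xi+\partial\nu_i$.

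The group $\G_1'$ contains $V\times V^R$. Take $x$ in the first factor and $y,z$ in the $i$-th copy of $V$ in the second. The class $x\wedge y\wedge z\in H_3(\G_1')$ dies in $H_3(\G_1)$ and under $f_j$ for $j\ne i$, while $f_i$ sends it to $x\wedge y\wedge z$. Adding boundaries of such classes to $\xi_0$, we obtain $\xi_1$ which still maps to $o(E_1/\G_1)$ and satisfies
\[
f_{i*}\xi_1=\xi+\partial\lambda_i\qquad(1\le i\le R).
\]
By Lemma \ref{cubic}, the step $(E_1,\G_1',\G_1,\xi_1)$ has a solution with error $\partial\lambda$, for some $\lambda\in\Lambda^3V$. Its image under $f_i$ is a solution of the original step with error $\partial(\lambda_i+\lambda)$. Choose $i$ with $\lambda_i=-\lambda$.
\end{proof}

This completes the proof of Theorem \ref{embed}.

\section{Global deformation theory}

We return to $\rho_n$ and $\delta$, with $F$ totally real. Let $\G$ be the image of $(\rho_n,\delta,\chi)$. Put
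\[
E_\infty=\{(g,\gamma)\in\GL_2(\Om)\times\G:\ g\equiv\rho_n(\gamma),\ \det g=\delta(\gamma)\},\qquad E_j=E_\infty/N_j .
\]
A lift of $\rho_n$ modulo $\pi^j$ with determinant $\delta$ is the same as a map to $E_j$ over $\G$.

By \cite[V.2.4]{Laz}, the cohomology of $N_n$ in a finite-dimensional $\Q_p$-representation embeds in that of its Lie algebra. The Lie algebra is semisimple, so this vanishes in degrees $1$ and $2$ by Whitehead's lemmas. Hence $H^1(N_n,T)$ and $H^2(N_n,T)$ are finite for every lattice $T$, and so are $H_1(N_n)$ and $H_2(N_n)$. By \eqref{HS}, the group
\begin{equation}\label{finite}
H_2(E_\infty/\G)=\varprojlim_j H_2(E_j/\G)
\end{equation}
is finite. A local family defines a class $o$ in it.

\begin{thm}\label{abstract}
If a local family has $o=0$, then $\rho_n$ has a geometric lift with the five properties listed in Theorem A.
\end{thm}

We first fix some constants. Put $A_j=\g/\pi^j$, and let $\ell(\cdot)$ denote length over $\Om$. The representation $\g\otimes K$ of $N_n$ is absolutely irreducible. Together with the finiteness above, this gives an integer $b$ such that, for all $j$ and for $A=A_j$ or $A_j^*$:
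\begin{itemize}
\item $\ell(H^0(E_\infty,A))\le b$ and $\pi^bH^1(E_\infty,A)=0$;
\item an element outside $\pi^{i+1}A$ generates an $\Om[N_n]$-module containing $\pi^{i+b}A$.
\end{itemize}
Put $b'=6b+e$ and $r=2b'+1$. Choose $z\ne1$ in $\G$ near $1$, and let $a$ be the square root of $\delta(z)/\chi(z)$ near $1$. We may assume that
\[
\gamma_0=\bigl(a\mat{\chi(z)}001,z\bigr)
\]
lies in $E_\infty$ and that $c_0=\val(\chi(z)-1)\ge r$. Then $\gamma_0$ acts trivially on $A_r$ and $A_r^*$.

Choose charts at the $\rho_v$, $v\in S$, by Propositions \ref{away} and \ref{atp}. Finally choose an even $M\ge\max(2n,4r)$ such that $M-2r$ exceeds $c_0$ and the depths of these charts. We also require that $M-r\ge t$, and that $N_{M-r}$ lies in the Frattini subgroup of $N_n$.

\subsection{Getting to mod $\pi^M$}
Let $\U\subset N_n/N_M$ consist of $1$ and the $\GL_2(\Om)$-conjugates of the matrices $\mat1x01$ with $n\le\val x\le M/2$. The nilpotent matrices span $\mathfrak{sl}_2(\F)$, and every element of $\pi^{j+1}\Om$ is a sum of two elements of valuation $j$. So each of the groups $N_j/N_M$, for $n\le j\le M/2$, is generated by its elements in $\U$. The last of them is abelian.

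Theorem \ref{embed} gives a surjection $\rho_M:G_F\to E_M$. After conjugating the $\rho_v$ and their charts, we have $\rho_M|_{G_v}\equiv\rho_v$ for $v\in S$. We take $Z$ so small that at each new ramified prime $w$ we have $\rho_M(\sigma_w)\equiv1\bmod\pi^M$ and $q_w\equiv\delta(\sigma_w)\equiv1\bmod4\pi^M$. Then $\rho_M|_{G_w}$ lifts to a conjugate of $\St(a_w,x,0)$, with $a_w^2q_w=\delta(\sigma_w)$ and $\val x\le M/2$. By Lemma \ref{steinberg} this lift has a chart of depth at most $M/2$.

We now have a finite set $\Sigma\supset S$ containing the ramification of $\rho_M$, and at each $v\in\Sigma$ a chart of depth $c_v\le M-2r$ centred at a lift of $\rho_M|_{G_v}$.

\subsection{Exponent $M$ and above}
For $j\le r$, let $L_{v,j}\subset H^1(G_v,A_j)$ be the image of $T_v/\pi^j$. Let $\Sel_j\subset H^1(G_\Sigma,A_j)$ be the Selmer group of these conditions, and let $\Sel_j^*$ be the dual Selmer group.

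\begin{lemma}\label{balance}
If $\pi^j\Sel_r=0$, with $j\le r$, then $\pi^{j+4b}\Sel_r^*=0$.
\end{lemma}
\begin{proof}
The module $T_v/\pi^j$ is free of rank $d_v$ and contains the coboundaries. So $\ell(L_{v,j})-\ell(H^0(G_v,A_j))=j(d_v-3)$. These numbers sum to zero, and Wiles' formula \cite[8.7.9]{NSW} gives
\[
|\ell(\Sel_j)-\ell(\Sel_j^*)|=|\ell(H^0(G_F,A_j))-\ell(H^0(G_F,A_j^*))|\le b .
\]
By freeness, $L_{v,j}$ is the preimage of $L_{v,r}$ under $A_j\hookrightarrow A_r$. It is also the image of $L_{v,r}$ under reduction, so $L_{v,j}^\perp$ is the preimage of $L_{v,r}^\perp$. The long exact sequences now show that the maps $\Sel_j\to\Sel_r[\pi^j]$ and $\Sel_j^*\to\Sel_r^*[\pi^j]$ have kernels and cokernels of length at most $b$. Hence $\ell(\pi^j\Sel_r^*)\le\ell(\pi^j\Sel_r)+4b$.
\end{proof}

\begin{prop}\label{kill}
We can enlarge $\Sigma$ by finitely many primes, with Steinberg charts of depth $c_0$, so that $\pi^{r-1}\Sel_r^*=0$.
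\end{prop}
\begin{proof}
Suppose that $\pi^{r-1}\Sel_r^*\ne0$. By Lemma \ref{balance} there are $f\in\Sel_r$ and $\phi\in\Sel_r^*$, neither of them killed by $\pi^{r-4b-1}$. Let $H=\ker(G_F\to E_M)$. Since $\pi^b$ kills the classes inflated from $E_M$, the homomorphisms $f|_H$ and $\phi|_H$ are not killed by $\pi^{r-5b-1}$. Their images are stable under $N_n$, so they span modules containing $\pi^{6b}A_r$ and $\pi^{6b}A_r^*$.

Consider the two functions $g\mapsto f(g)_{11}$ and $g\mapsto\phi(g)|_{\Om e_2}$, with values in free $\Om/\pi^r$-modules of rank one. On $H$ each of them takes a value of valuation at most $6b$. So modulo $\pi^{b'+1}$ each maps $H$ onto a group of order at least $p^2\geq4$. It follows that in the coset of $H$ above $\gamma_0$ there is an element where both have valuation at most $b'$. Let $w$ be a new prime with Frobenius near this element. Then $\rho_M|_{G_w}$ lifts to some $\St(a_w,0,0)$ with determinant $\delta$, and we add $w$ to $\Sigma$ with the chart of Lemma \ref{steinberg}.

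Let $\Sel_r'$ be the new Selmer group. For $h\in\Sel'_r$, reciprocity with the multiples of $\phi$ shows that $h(\tau_w)$ lies in a submodule of $\Om e_2/\pi^r$ of length at most $b'$. The classes with $h(\tau_w)=0$ form the kernel of $h\mapsto h(\sigma_w)_{11}$ on $\Sel_r$, and this map has image of length at least $r-b'$. So
\[
\ell(\Sel_r')\le\ell(\Sel_r)-(r-b')+b'<\ell(\Sel_r),
\]
and the process terminates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abstract}]
For $k\ge M$ we construct lifts $\rho^{(k)}:G_\Sigma\to E_k$ and parameters $t_v\in\pi^r\Om^{d_v}$ such that $\rho^{(k)}|_{G_v}\equiv\rho_{v,t_v}\bmod\pi^k$ for all $v\in\Sigma$. We start with $\rho^{(M)}=\rho_M$ and $t_v=0$.

The problem of lifting $\rho^{(k)}$ to $E_{k+r}$, with the local lifts $\rho_{v,t_v}$, has a class $\epsilon\in H^2_c(G_\Sigma,A_r)$. Put $i=k-r+1$. The problem of lifting $\rho^{(k)}\bmod\pi^i$ to $E_{k+1}$, with the same local lifts, has class the image of $\epsilon$ under $N_k/N_{k+r}\to N_i/N_{k+1}$. This image is $\pi^{r-1}\epsilon$, which vanishes on $\Sel_r^*$ by Proposition \ref{kill}. So it is a sum of local functionals coming from the $L_{v,r}$.

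Since $T_v$ contains the coboundaries, we obtain $\rho^{(k+1)}\equiv\rho^{(k)}\bmod\pi^i$ whose restriction to $G_v$ is $(1+\pi^iz_v)\rho_{v,t_v}$, with $z_v\in T_v$. As $i-c_v\ge r$, formula \eqref{taylor} shows that this restriction lies on the chart, for a parameter congruent to $t_v$ modulo $\pi^{i-c_v}$.

The representations and the parameters converge. The limit $\rho$ is unramified outside $\Sigma$, lies on the chart at each $v\in\Sigma$, and is congruent to $\rho_M$ modulo $\pi^{M-r}$. This gives the first four properties. The image under $\rho$ of $\ker(G_F\to\G)$ is a closed subgroup of $N_n$ which maps onto $N_n/N_{M-r}$, so it is all of $N_n$.
\end{proof}

\section{Computing the obstruction}

\begin{lemma}\label{schur}
Let $p$ be odd and $\F\ne\F_3$. Then $H_2(N_n)_\G$ is generated by the symbols $\{u,u'\}$, where $u,u'\in N_n$ lie in a common $\GL_2(\Om)$-conjugate of the upper unipotent subgroup.
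\end{lemma}
\begin{proof}
Write $N_n=\mathcal F/\mathcal R$ with $\mathcal F$ a free pro-$p$ group. The group $[\mathcal F,\mathcal F]/[\mathcal F,\mathcal R]$ is functorial in $N_n$, and the kernel of its map to $N_n$ is $H_2(N_n,\Z_p)$. Let $C$ be its quotient by the symbols in the statement, and let $Q=\ker(C\to N_n)$. We will show that $Q$ has a filtration on whose quotients $\GL_2(\Om)$ acts trivially. Complex conjugation then acts by $-1$ on the quotients of $Q(-1)$, so $Q(-1)_\G=0$, as required.

Write $x\wedge y\in C$ for the commutator of lifts of $x,y\in N_n$. Let $C_j$ be the closed subgroup generated by the $x\wedge y$ with $x\in N_a$, $y\in N_b$, $a,b\ge n$ and $a+b\ge j$. Then $C_{2n}=C$ and $\bigcap C_j=1$. The commutator identities give $\F_p$-bilinear maps
\[
\langle\ ,\ \rangle_{a,b}:\mathfrak{sl}_2(\F)\times\mathfrak{sl}_2(\F)\to C_{a+b}/C_{a+b+1},
\]
whose values generate the graded pieces. For nilpotent $X$ and $s,s'\in\F$ we have $\langle sX,s'X\rangle_{a,b}=0$.

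The tensors $sX\otimes s'X$ span the kernel of the surjection
\[
\mathfrak{sl}_2(\F)\otimes_{\F_p}\mathfrak{sl}_2(\F)\to\mathfrak{sl}_2(\F)\oplus\F,\qquad X\otimes Y\mapsto([X,Y],\tr XY).
\]
Indeed their span is a module over $\F\otimes_{\F_p}\F=\prod_i\F$, so we may treat each factor separately. Take $X$ with coordinates $(1,t,t^2)$ in a suitable basis. In the $i$-th factor, $X\otimes X$ has coordinates $t^{k+p^il}$ with $0\le k,l\le2$. For $i\ne0$ these are nine independent functions on $\F$. For $i=0$ they span a space of dimension five, as $|\F|\ge5$, and five is the dimension of the kernel in that factor. Hence
\[
\langle X,Y\rangle_{a,b}=\alpha_{a,b}([X,Y])+\beta_{a,b}(\tr XY)
\]
for equivariant additive maps $\alpha_{a,b}$ and $\beta_{a,b}$.

Let $x\in N_a$ and $y\in N_b$ be unipotent elements with leading term $X$, in a common unipotent subgroup. Conjugate the relation $x\wedge y=1$ by an element of $N_1$ with leading term $Y$. Modulo $C_{a+b+2}$ this gives
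\[
\langle X,[Y,X]\rangle_{a,b+1}+\langle[Y,X],X\rangle_{a+1,b}=0 .
\]
Now $\tr(X[Y,X])=0$, and $[X,[Y,X]]$ runs through $\F X$. So $\alpha_{a,b+1}=\alpha_{a+1,b}$, and $\alpha_{a,b}$ depends only on $a+b$. The kernel of $C_j/C_{j+1}\to N_j/N_{j+1}$ is therefore generated by the images of the $\beta_{a,b}$, on which $\GL_2(\Om)$ acts trivially. The groups $Q\cap C_j$ form the required filtration.
\end{proof}

For odd $p$ we have $N_n^{\rm ab}=N_n/N_{2n}=A_n$, since the bracket on $\mathfrak{sl}_2(\F)$ is surjective. So $o$ has an image $o^{\rm lin}$ in the dual of $H^1(\G,A_n^*)$.

\begin{prop}\label{algebraic}
Let $p$ be odd and $\F\ne\F_3$. If a local family has $o^{\rm lin}=0$, the conclusion of Theorem \ref{abstract} holds.
\end{prop}
\begin{proof}
By \eqref{HS} and Lemma \ref{schur}, $o$ is a sum of symbols $\{u,u'\}$, with $u,u'$ simultaneously conjugate to $\mat1x01$, $\mat1y01$. For each of them take a prime $w\notin S$ with Frobenius near $1$ in $\G$. Replace $\rho_w$ by the corresponding conjugate of $\St(a,\pm x,y)$, with $a$ near $1$ and $a^2q_w=\delta(\sigma_w)$. By \eqref{finite} and Lemma \ref{change}(b), this makes $o=0$ for a suitable choice of signs. Add these primes to $S$ and apply Theorem \ref{abstract}.
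\end{proof}

\begin{proof}[Proof of Theorem A]
Condition (1) implies (2) by reciprocity for the Brauer group, and it clearly implies (3). A reciprocal family has $o=0$. By \eqref{finite} there is $m$ such that $H_2(E_\infty/\G)\to H_2(E_m/\G)$ is injective, and for this $m$ a family as in (3) also has $o=0$. In both cases Theorem \ref{abstract} applies. Finally let $p$ be odd and $\F\ne\F_3$. A family as in (3) with $m=2n$ has $o(E_{2n}/\G)=0$, hence $o^{\rm lin}=0$, and Proposition \ref{algebraic} applies.
\end{proof}

\begin{proof}[Proof of Theorem B(a)]
We may take the lifts unramified at almost all primes. By class field theory there is a character $\delta$ which agrees with $\det\rho_v$ on each $I_v$, and it lifts $\det\rho_n$. Unramified twists of the $\rho_v$, together with an odd lift at infinity, then form a local family. By Proposition \ref{algebraic} and d\'evissage, it suffices to prove $H^1(\G,A_1^*)=0$, where $A_1^*=\mathrm{ad}^0\bar\rho\otimes\omega$.

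Suppose that $\bar\rho$ is irreducible. By Dickson's classification, its projective image has no cyclic quotient of order $p-1\ge4$. So some $g\in\G$ has $\bar\rho(g)$ scalar and $\omega(g)\ne1$. The prime-to-$p$ part of $g$ is central in $\G$ and acts on $A_1^*$ by $\omega(g)$. Hence the cohomology vanishes.

Suppose that $\bar\rho$ is reducible, and let $\psi$ be the ratio of its two characters. Then $\G$ is an extension of an abelian group of order prime to $p$ by a pro-$p$ group. The characters occurring in the Frattini quotient of the latter are among $1$ and the $\psi^{\pm p^i}$. The characters in $A_1^*$ are $\omega$ and $\omega\psi^{\pm1}$. As $\omega$ and $\psi$ are odd, the two lists meet only if $\psi=\omega^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem B(b)]
Let $\Om=\Z_p[\zeta_p]$ and $d=2(p-1)$. Put $j=p$ if $p$ is odd and $j=4$ if $p=2$, and let $n=j+1$. Then
\[
\chi^{-d}\equiv1+\pi^{j-1}\theta\pmod{\pi^j}
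\]
for a nonzero homomorphism $\theta:G_\Q\to\F_p$. Choose a prime $q$ which splits completely in $\Q(\mu_{p^3},p^{1/p})$, and a character $\nu$ of order $p$ and conductor $q$. Then $\nu$ is trivial at $p$ and $\infty$, and $\theta$ is trivial at $q$ and $\infty$. Put $\psi=\nu\chi^{-d}$ and $\eta=\chi\psi^{-1}$.

The class $\phi=\pi^{j-1}\theta\in H^1(G_\Q,\Om/\pi^j(\psi))$ is locally trivial. At $q$ this is clear. Where $\nu$ is trivial, $\phi=\psi-1$ is a coboundary. At the remaining primes $\phi$ is unramified and $\psi(\sigma_v)-1$ has valuation $1$. An everywhere locally trivial class in $H^2(G_\Q,\F_p)$ is zero, so $\phi$ lifts to a cocycle $\tilde\phi$ with values in $\Om/\pi^n(\psi)$.

Choose $g$ with $\chi(g)=1$, $\nu(g)\ne1$, and $h$ with $\nu(h)=1$, $\theta(h)\ne0$. Then
\[
\tilde\phi([g,h])=(\psi(g)-1)\tilde\phi(h)-(\psi(h)-1)\tilde\phi(g)
\]
has valuation $j$, so it is nonzero. Let $S$ consist of $p$, $q$, $\infty$ and the primes where $\tilde\phi$ ramifies. Let $l\notin S$ be a prime with Frobenius near $[g,h]$. Then $\tilde\phi(\sigma_l)\ne0$, the numbers $l$ and $\psi(\sigma_l)$ are near $1$ in $\Om$, and $l$ is a $p$-th power in $\Q_v$ for all $v\in S$. Let $b$ be a cocycle representing the Kummer class of $l$ in $H^1(G_\Q,\F_p(1))$, and put
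\[
\rho_n=\begin{pmatrix}\eta&\pi^{n-1}b\\0&1\end{pmatrix}.
\]
This has a local family with $\delta=\eta$. At $v\in S$ take a conjugate of $\eta\oplus1$, which is odd and has Hodge--Tate weights differing by $d+1$. At $l$ take a suitable $\St(a,x,y)$. Elsewhere take unramified lifts.

Suppose that $\rho_n$ lifts modulo $\pi^{2n-1}$, and write the upper right entry of the lift as $\pi^{n-1}B$. The diagonal entries are $\eta$ and $1$ modulo $\pi^n$, so $B$ is a cocycle in $\Om/\pi^n(\eta)$ which lifts $b$. If the lift is defined over an extension of $\Om$, we get such a cocycle by applying an $\Om$-linear retraction onto $\Om$.

Since $\eta\psi=\chi$, reciprocity gives $\sum_v\inv_v(B\cup\tilde\phi)=0$. Locally $\tilde\phi=\pi^{n-1}\theta_v$ with $\theta_v\in H^1(G_v,\F_p)$, and $\theta_v$ can be taken unramified for $v\notin S$. Hence $\sum_v\inv_v(b\cup\theta_v)=0$. The terms with $v\in S$ vanish because $b$ is trivial there. The terms with $v\notin S\cup\{l\}$ vanish because both classes are unramified. The term at $l$ is nonzero, because $b$ is ramified and $\theta_l\ne0$. This is a contradiction.
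\end{proof}

\section{Modularity}

Let $F=\Q$. We say that $\rho_n$ is \emph{modular over $\Om$} if it is the reduction of a representation $G_\Q\to\GL_2(\Om)$ which, up to a power of $\chi$, is attached to a cuspidal newform of weight at least $2$.

We use the following case of the Fontaine--Mazur conjecture. An odd, absolutely irreducible, finitely ramified two-dimensional $p$-adic representation of $G_\Q$, which is de Rham at $p$ with distinct weights, is a cyclotomic twist of the representation of such a newform. For $p\ge3$ its proof was completed in \cite{Pan,Zha}. For $p=2$ it is the main theorem of the recent preprint \cite{OAI}, on which the case $p=2$ of the next statement depends. Theorems A and B use none of these results.

\begin{thm}\label{modular}
A continuous representation $\rho_n:G_\Q\to\GL_2(\Om/\pi^n)$ is modular over $\Om$ if and only if it has a reciprocal local family for some $\delta$. If $p$ is odd and $\F\ne\F_3$, this holds if and only if it has a lift modulo $\pi^{2n}$ with a local family. The modular lift can be chosen with the five properties of Theorem A. In particular, if the weights of $\rho_p$ differ by $k-1$, the newform has weight $k$.
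\end{thm}
\begin{proof}
The representation attached to a newform of weight at least $2$ is geometric, so the conditions are necessary. Conversely, the lift given by Theorem A has image containing $N_n$. It is therefore absolutely irreducible, and the result just quoted applies.
\end{proof}

\end{document}
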